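\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,a4wide,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remin}[thm]{Reminder}
\numberwithin{equation}{section}

\begin{document}

\title{Area bounds for scalar curvature without the spin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

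\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge4$ which admits an area-nonincreasing Lipschitz map of non-zero degree to the unit $n$-sphere. We prove that $\min\scal_g$ is bounded by a constant which depends only on $n$. The manifold need not be spin, and the Lipschitz constant of the map is arbitrary. Up to the value of the constant, this removes the spin condition from the area inequality of Gromov--Lawson and Llarull.

The proof converts largeness in the sense of area into largeness in the sense of length. We show that any number of $1$-forms with small exterior derivatives can be made bounded, modulo exact forms, by enlarging the metric. The loss of weighted scalar curvature does not depend on the number of forms.
\end{abstract}

\maketitle

\section{Introduction}

A manifold of large scalar curvature cannot be large. For spin manifolds, Gromov and Lawson \cite{GL} discovered that this remains true when size is measured only by areas of surfaces. The sharp form of their inequality is due to Llarull. We write $\Sph^n$ for the unit sphere.

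\begin{thm}[{\cite[Theorem C]{Lla}}]\label{Llarull}
Let $(M,g)$ be a closed connected Riemannian spin manifold of dimension $n\ge3$ with $\scal_g\ge n(n-1)$. Then every smooth area-nonincreasing map $M\to\Sph^n$ of non-zero degree is an isometry.
\end{thm}

Cecchini, Hanke and Schick \cite{CHS} extended this theorem, for even $n$, to Lipschitz maps and $W^{1,p}$-metrics. They drew attention to two limitations of the theory. It was not known whether the spin condition is needed, and the area hypothesis appeared to be out of reach of every method except the Dirac operator.

For $1$-Lipschitz maps the spin condition has since been removed, by Cecchini--Wang--Xie--Zhu \cite{CWXZ} for $n=4$ and by Wang--Wang--Xie--Zhu \cite{WWXZ} for all $n$. The area version is recorded as open for $n\ge4$ in the introduction of \cite{WWXZ}. The difficulty is that an area-nonincreasing map may expand one direction by an arbitrary factor, whereas hypersurface methods require gradient bounds. As far as we know, no bound of the form $\min\scal_g\le C(n)$ was available for non-spin manifolds in any dimension $n\ge4$. We prove such a bound.

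\begin{dfn}
The \emph{area dilation} of a Lipschitz map $f$ is $\dil_2(f)=\operatorname{ess\,sup}\|\Lambda^2df\|$, where $\|\cdot\|$ is the operator norm. For a smooth metric $g$ on a closed manifold, $\lambda(g)$ denotes the lowest eigenvalue of $-4\Delta_g+\scal_g$, as in Perelman \cite{Per}. Note that $\lambda(g)\ge\min\scal_g$.
\end{dfn}

\begin{thmx}\label{A}
For each $n\ge4$ there is a constant $C_n$ with the following property. Let $(M,g)$ be a closed connected smooth Riemannian $n$-manifold and let $f\colon M\to\Sph^n$ be a Lipschitz map of non-zero degree, taken modulo $2$ if $M$ is not orientable. Then
\[
 \min\scal_g\le\lambda(g)\le C_n\dil_2(f).
\]
\end{thmx}

\begin{rem}
\begin{enumerate}[(a)]
\item Our constant is not sharp. Whether $C_n=n(n-1)$ is possible, and whether rigidity holds, remains open.
\item By composing with a map of degree one, we may replace $\Sph^n$ by any closed connected oriented Riemannian $n$-manifold. The constant then depends on this target. In particular, on any closed manifold, the metrics which give each surface at least the area that it has in a fixed metric obey a common upper bound for $\min\scal$.
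\end{enumerate}
\end{rem}

The bound passes to both settings studied in \cite{CHS}.

\begin{cor}\label{rough}
Let $M$ be a compact connected oriented smooth manifold of dimension $n\ge4$ with a Riemannian metric $g$, and let $f\colon M\to\Sph^n$ be Lipschitz with $\dil_2(f)\le1$. Assume one of the following.
\begin{enumerate}[(a)]
\item $M$ is closed, $g\in W^{1,p}$ with $p>n$, $\scal_g\ge\sigma$ in the distributional sense of \cite{LL}, and $\deg f\ne0$.
\item $g$ is smooth with $\scal_g\ge\sigma$ and mean convex boundary, $f$ maps $\partial M$ into a hemisphere, and $f$ has non-zero degree relative to this hemisphere.
\end{enumerate}
Then $\sigma\le C_n$.
\end{cor}

Theorem \ref{A} rests on the following result, whose proof takes up most of the paper.

\begin{thmx}\label{B}
For each $n\ge3$ there is $\eps_n>0$ with the following property. Let $(M,g_0)$ be a closed connected Riemannian $n$-manifold with $\lambda(g_0)\ge1$, and let $\beta_1,\dots,\beta_q$ be smooth $1$-forms with $|d\beta_i|_{g_0}\le\eps_n$. Then there are a smooth metric $g\ge g_0$ and smooth functions $u_i$ such that
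\[
 \lambda(g)\ge\tfrac1{10},\qquad |\beta_i+du_i|_g\le3\quad(1\le i\le q).
\]
\end{thmx}

It is essential that $\eps_n$ is independent of $q$. We apply Theorem \ref{B} to the pull-backs of so many forms on $\Sph^n$ that the image of each loop of bounded $g$-length bounds a chain of small area. If $\deg f\ne0$, this forces $(M,g)$ to have large filling radius, which is excluded by the following recent theorem.

\begin{thm}[{\cite[Theorem 1.1]{OAI1}}]\label{width}
For $n\ge4$ there is $D_n$ such that each closed connected Riemannian $n$-manifold with $\lambda(g)\ge1$ admits a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $D_n$.
\end{thm}

The technique of stretching a metric along a graph while keeping a weighted measure fixed is taken from \cite{OAI1,OAI2}, where functions are shortened. It goes back to Schoen and Yau's use of Jang's equation \cite{SY}. For forms which are not closed a new error term appears, and treating the forms one at a time gives a loss which grows with $q$. We avoid this by enlarging the metric until a penalized version of $\lambda$ can hardly be improved. Such metrics satisfy Bochner's inequality asymptotically. The resulting heat flow estimates involve $n$, but not $q$.

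Section \ref{s:stretch} computes the effect of one stretch. Section \ref{s:var} introduces the variational problem and states the key estimate, Proposition \ref{key}. Section \ref{s:bochner} establishes the Bochner inequality, and Section \ref{s:heat} deduces the key estimate from it. The main theorems are proved in Section \ref{s:proofs}.

\section{Stretching a metric along a vector field}\label{s:stretch}

Let $M$ be closed and connected, of dimension $n\ge3$. Tensors carry the Hilbert--Schmidt norm, and vectors are identified with $1$-forms by the metric in use. For a smooth positive measure $m=e^{-\phi}\vol_g$ put
\[
 S(g,m)=\scal_g+2\Delta_g\phi-|\nabla\phi|^2,\qquad \dv Y=\dv_gY-Y\phi .
\]
The operator $\dv$ on vector fields depends only on $m$. If $\mu=w^2\vol_g=\zeta^2m$, then
\begin{equation}\label{energy}
 E_g(\mu):=\int\bigl(4|\nabla w|^2+\scal_gw^2\bigr)\,d\!\vol_g=\int\bigl(4|\nabla\zeta|^2+S(g,m)\zeta^2\bigr)\,dm .
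\end{equation}
Hence $\lambda(g)\ge\min S(g,m)$. For a vector field $Y$ with $|Y|<1$, the \emph{stretch} of $g$ along $Y$ is the metric $g_Y\ge g$ given by $g_Y^{-1}=g^{-1}-Y\otimes Y$. The next formula extends the graph comparison of \cite{OAI1} to the case where $Y^\perp$ is not integrable.

\begin{lem}\label{formula}
Where $Y\ne0$, write $Y=ke$ with $|e|=1$ and put $l=\sqrt{1-k^2}$. Let $\II_\pm$ be the symmetric and skew parts of $\nabla e$ on $e^\perp$. Then
\begin{align*}
 S(g_Y,m)-S(g,m)={}&k^2|\II_+|^2-\frac{k^2}{l^2}|\II_-|^2+\frac{(ek)^2}{l^2}-2\langle\nabla_ee,\nabla\log l\rangle\\
 &-|\nabla^\perp\log l|^2+(\dv Y)^2+2Y(\dv Y).
\end{align*}
\end{lem}

\begin{proof}
In an orthonormal frame with $[e_i,e_j]=\sum c_{ij}^re_r$ and $d_i=\dv e_i$ we have
\[
 S=-\sum(2e_id_i+d_i^2)-\tfrac14\sum(c_{ij}^r)^2-\tfrac12\sum c_{ij}^rc_{ir}^j .
\]
Take $e_0=e$ and let $a,b,c$ denote the other indices. We obtain a $g_Y$-orthonormal frame by replacing $e$ with $le$. This does not change $d_a$, $c_{ab}^c$ or the products $c_{a0}^bc_{ab}^0$. The other terms of $S$ add up to
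\[
 -|\II_+|^2-|\II_-|^2-|\nabla_ee|^2-2ed_0-d_0^2 .
\]
Here $\II_+,\II_-,\nabla_ee,d_0$ are replaced by $l\,\II_+$, $\II_-/l$, $\nabla_ee+\nabla^\perp\log l$, $ld_0+el$. The last two terms therefore change by $(\dv Y)^2+2Y(\dv Y)+(ek)^2+(el)^2$, and the formula follows.
\end{proof}

We use two consequences. Put $Q(Y)=\tr(\nabla Y\circ\nabla Y)-(\dv Y)^2$. Since
\[
 \tr(\nabla Y\circ\nabla Y)=k^2(|\II_+|^2-|\II_-|^2)+(ek)^2+\langle\nabla_ee,\nabla k^2\rangle,
\]
we get for $|Y|^2\le\frac12$
\begin{equation}\label{small}
 S(g_Y,m)-S(g,m)\ge Q(Y)+2\dv(Y\dv Y)-C|Y|^2|\nabla Y|^2 .
\end{equation}

A \emph{profile} is a bounded smooth function $k$ on $[0,\infty)$ with bounded positive derivative such that $k(s)/s$ is a smooth function of $s^2$. For a $1$-form $\alpha$ put $s=|\alpha|$ and $k(\alpha)=k(s)\alpha/s$. Let $Y=k(\alpha)$, and assume $k<1$ and $\rho:=skk'/l^2\le1$. Then $\nabla\log l=-\rho\nabla\log s$, $\nabla_ee=\nabla^\perp\log s+d\alpha(e,\cdot)/s$ and $|\II_-|\le|d\alpha|/s$. Hence
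\begin{equation}\label{graph}
\begin{split}
 S(g_Y,m)-S(g,m)\ge{}&k^2|\II_+|^2+(ek)^2+\tfrac\rho2|\nabla^\perp\log s|^2-\Bigl(2\rho+\frac{k^2}{l^2}\Bigr)\frac{|d\alpha|^2}{s^2}\\
 &+(\dv Y)^2+2Y(\dv Y).
\end{split}
\end{equation}
The estimates which we derive from Lemma \ref{formula} extend to the zeros of $Y$ by continuity, being trivial in the interior of the zero set.

\begin{lem}\label{solve}
Let $k$ be a profile, $\beta$ a smooth $1$-form, $f$ a smooth function and $p>0$. Then $\dv k(\beta+du)=pu-f$ has a smooth solution $u$.
\end{lem}

\begin{proof}
We use the continuity method for the data $(t\beta,tf)$. The linearization is invertible because $p>0$, and the maximum principle bounds $u$. Put $\alpha=\beta+du$ and $a^{ij}=\partial k(\alpha)^i/\partial\alpha_j$, a bounded positive definite tensor. Commuting derivatives gives
\[
 \nabla_\alpha\dv k(\alpha)=\dv\bigl(\tfrac12a\nabla s^2+d\beta(k(\alpha),\cdot)\bigr)-a^{ij}\nabla_i\alpha^r\nabla_r\alpha_j-(\mathrm{Ric}+\nabla^2\phi)(\alpha,k(\alpha)).
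\]
The skew part of $\nabla\alpha$ is bounded. So at a maximum of $s$ the right hand side is at most $C(1+s)$, while the left hand side is at least $ps^2-Cs$. This bounds $du$. The De Giorgi--Nash and Schauder estimates \cite{GT} now bound all higher derivatives.
\end{proof}

We can prove the conclusion of Theorem \ref{B} directly if $S$ is already very large wherever one of the forms is too long.

\begin{prop}\label{soft}
For each $q$ there is $\kappa(q)$ with the following property. Let $\alpha_1,\dots,\alpha_q$ be smooth $1$-forms with $|d\alpha_i|\le1$ and
\[
 S(g,m)\ge\tfrac14+\kappa(q)\sum_i(|\alpha_i|-1)_+ .
\]
Then there are $g'\ge g$ and smooth $u_i$ with $S(g',m)\ge\frac1{10}$ and $|\alpha_i+du_i|_{g'}\le3$.
\end{prop}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, zero exactly on $[0,2]$, and equal to $1$ on $[3,\infty)$. For $\nu>0$ define a profile by
\[
 k^2=\frac\psi{1+\psi},\qquad\psi(s)=\nu s^2+\frac29\int_0^st\chi(t)\,dt .
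\]
Then $1+\psi\ge(\nu+\frac19)s^2$, so that $\rho\le1$ and $ls\le3$. Moreover $(2\rho+k^2/l^2)/s^2\le3\nu+\chi(s)$. Choose $s_0>2$ with $\chi(s_0)\le\frac1{20q}$. Next choose $p$ with $pk(s_0)\ge1$ for all $\nu$, and then $\nu$ with $3\nu+2p\sqrt\nu\le\frac1{20q}$. Put $\kappa(q)=2p$.

Solve $\dv Y=pu_1$ with $Y=k(\alpha_1+du_1)$. By \eqref{graph}, stretching along $Y$ changes $S$ by at least
\[
 -3\nu-\chi(s)+2pk(s)(s-|\alpha_1|)\ge-\tfrac1{10q}-2p(|\alpha_1|-1)_+ .
\]
The new norm of $\alpha_1+du_1$ is $ls\le3$. Stretching does not increase norms of forms, so we can treat $\alpha_2,\dots,\alpha_q$ in the same way.
\end{proof}

\section{A penalized eigenvalue}\label{s:var}

Fix $g_0$ with $\lambda(g_0)\ge1$, and let $m_0$ be its normalized volume measure. Fix forms $\beta_i$ with $|\beta_i|\le L$ and $|d\beta_i|\le\eps\le1$. All metrics below satisfy $g\ge g_0$, so these two bounds persist. For $k\in\mathbb Z$ put
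\[
 \ell_k=\max\{0,1-2^{-k/10}\},\qquad a_k=\tfrac1{200}\,2^{-k-|k|/6},\qquad\text{so that}\quad\sum_k2^ka_k<\tfrac18 .
\]
Choose $k_0<0<k_1$ with $a_{k_0}\ge2\sqrt nL$ and $2^{k_1}\ge2q\kappa(q)$. The index $k$ ranges from $k_0$ to $k_1$. Numbers $\sigma_k>0$ will be chosen in Section \ref{s:heat}.

\begin{dfn}
A \emph{$k$-datum} for $g$ consists of smooth functions $u_1,\dots,u_q$ and a continuous Riemannian metric $h$ such that
\begin{equation}\label{datum}
 (\beta_i+du_i)(v)\le\ell_k|v|_g+|v|_h\qquad(v\in TM,\ 1\le i\le q).
\end{equation}
Its \emph{price} is the function $\sqrt{\tr_gh}+\sigma_k\sum u_i^2$. For a probability measure $\mu$, let $A_k(g,\mu)$ be the infimum of the $\mu$-integrals of the prices of all $k$-data.
\end{dfn}

The price is at least $(\max_i|\beta_i+du_i|-\ell_k)_+$. Taking $h$ conformal to $g$ gives
\begin{equation}\label{upper}
 A_k(g,\mu)\le\sqrt n\,\inf_u\int\Bigl(\bigl(\max_i|\beta_i+du_i|-\ell_k\bigr)_++\sigma_k\sum u_i^2\Bigr)d\mu\le\sqrt nL .
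\end{equation}
Clearly $A_k$ is concave in $\mu$ and nonincreasing in $g$. Given $h_1,h_2$, put $r_i=\sqrt{\tr_gh_i}$ and $h=(r_1+r_2)(h_1/r_1+h_2/r_2)$. Then
\begin{equation}\label{sum}
 |v|_{h_1}+|v|_{h_2}\le|v|_h,\qquad\sqrt{\tr_gh}=r_1+r_2 .
\end{equation}
So the smooth functions which dominate the price of some $k$-datum form a convex set $\mathcal V_k$.

For $0<T\le1$ and $c=(c_k)$ with $0\le c_k\le2^k$ define
\[
 F_{g,c}(\mu)=E_g(\mu)+T\int\log\frac{d\mu}{dm_0}\,d\mu-\sum_kc_kA_k(g,\mu),\qquad\cF(g,c)=\inf_\mu F_{g,c}(\mu).
\]
Here and below $\mu$ is a smooth positive probability measure, unless stated otherwise. The entropy term keeps almost minimizers close to each other.

\begin{lem}\label{gibbs}
For each $\delta>0$ there are $V\in\sum c_k\mathcal V_k$ and a smooth positive probability measure $m$ with
\begin{equation}\label{pointwise}
 S(g,m)\ge\cF(g,c)-\delta^2+V-T\log\frac{dm}{dm_0}.
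\end{equation}
Consequently, for all $\mu=\zeta^2m$,
\begin{equation}\label{coercive}
 F_{g,c}(\mu)\ge\cF(g,c)-\delta^2+\int\bigl(4|\nabla\zeta|^2+T\zeta^2\log\zeta^2\bigr)dm .
\end{equation}
\end{lem}

\begin{proof}
The infimum $\cF$ does not change if we allow all probability measures $w^2\vol_g$ with $w\in W^{1,2}$. Indeed, pulling back data and using \eqref{sum} shows $F_{g,c}(\Phi_*\mu)\le F_{g,c}(\mu)+o(1)$ as a diffeomorphism $\Phi$ tends to the identity. Averaging over a suitable family of such $\Phi$ makes $\mu$ smooth, mixing with $m_0$ makes it positive, and $F_{g,c}$ is convex.

On this larger set, $E_g(\mu)+\int(T\log(d\mu/dm_0)-V)\,d\mu$ is convex in $\mu$ with $L^1$-compact sublevel sets, and it is affine in $V$. By the minimax theorem its infimum is at least $\cF-\delta^2$ for some $V\in\sum c_k\mathcal V_k$. The equation
\[
 -4\Delta_gw+\bigl(\scal_g-V+T\log(d\!\vol_g/dm_0)\bigr)w+2Tw\log w=0
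\]
has a smooth positive solution, since small and large constants are sub- and supersolutions. Let $m$ be the normalization of $w^2\vol_g$. Then $S(g,m)-V+T\log(dm/dm_0)$ is constant, and by \eqref{energy} this constant is the above infimum. This proves \eqref{pointwise}, and \eqref{coercive} follows from \eqref{energy}.
\end{proof}

\begin{dfn}
The triple $(g,c,T)$ is \emph{$\eta$-stationary} if $\cF(g',c)\le\cF(g,c)+\eta^2T$ for all smooth metrics $g'$ with $g\le g'\le(1+T)g$.
\end{dfn}

\begin{prop}\label{key}
There is $\eps_n>0$, depending only on $n$, such that for $\eps\le\eps_n$ the numbers $\sigma_k$ and a number $0<\eta\le\frac12$ can be chosen with the following property. If $(g,c,T)$ is $\eta$-stationary, $c_i=2^i$ for all $i<k$, and $F_{g,c}(\mu)\le\cF(g,c)+\eta T$, then $A_k(g,\mu)\le a_k$.
\end{prop}

Note that $\eta$ may depend on the forms $\beta_i$, but not on $g$ or $T$. The proof is by contradiction and occupies the next two sections.

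\section{A Bochner inequality for limits of stationary metrics}\label{s:bochner}

Let $(g_j,c^j,T_j)$ be $\eta_j$-stationary with $\eta_j\to0$. Put $\delta_j=\eta_jT_j$, and let $m_j$ be given by Lemma \ref{gibbs} for $\delta=\delta_j$. Limits in $j$ are taken along a fixed non-principal ultrafilter, and we often omit the index $j$. A sequence $\mu_j=\zeta_j^2m_j$ is called \emph{close} if
\[
 \lim_j\int\bigl(|\nabla\zeta_j|^2+|\zeta_j^2-1|\bigr)dm_j=0 .
\]
By \eqref{coercive} and Pinsker's inequality, this holds if $F_{g,c}(\mu)\le\cF(g,c)+\delta$ for all $j$.

\begin{lem}\label{test}
Let $g_j\le g_j'\le(1+O(\delta_j))g_j$, and assume that
\begin{equation}\label{step}
 S(g',m)\ge S(g,m)+\delta(\gamma+G+\dv Z)+\delta^2|Z|^2 ,
\end{equation}
where the functions $\gamma_j$ are uniformly bounded, $G_j\ge0$, and $Z_j$ are smooth vector fields. Then there is a close sequence $\mu_j$ such that for each $k$
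\[
 \lim_j\Bigl(\int\gamma\,dm+\int G\,d\mu+\frac{c_k}\delta\bigl(A_k(g,\mu)-A_k(g',\mu)\bigr)\Bigr)\le0 .
\]
\end{lem}

\begin{proof}
For large $j$ we have $g'\le(1+T)g$. So there is $\mu=\zeta^2m$ with $F_{g',c}(\mu)\le\cF(g,c)+2\eta\delta$. By \eqref{energy} and integration by parts,
\[
 E_{g'}(\mu)-E_g(\mu)\ge\delta\int(\gamma+G)\,d\mu-2\int|\nabla\zeta|^2dm .
\]
Adding \eqref{coercive} we obtain
\[
 \int\bigl(2|\nabla\zeta|^2+T\zeta^2\log\zeta^2\bigr)dm+\delta\int(\gamma+G)\,d\mu+\sum_kc_k\bigl(A_k(g,\mu)-A_k(g',\mu)\bigr)\le2\eta\delta+\delta^2 .
\]
Since $\gamma$ is bounded and $\delta/T\to0$, the sequence $\mu_j$ is close. Now divide by $\delta$.
\end{proof}

\begin{remin}
Let $(\Omega,m)$ be the ultraproduct of the probability spaces $(M,m_j)$, see Loeb \cite{Loeb}. Using measurable $g_j$-orthonormal frames, we regard vector fields as $\R^n$-valued functions. A sequence $v_j$ is \emph{uniformly integrable} if $\lim_{R\to\infty}\lim_j\int_{|v_j|>R}|v_j|\,dm_j=0$. It then has a limit $v\in L^1(\Omega)$, and $\int v\,dm=\lim\int v_j\,dm_j$. Limits commute with continuous pointwise operations and satisfy Fatou's lemma. Every bounded function on $\Omega$ is a limit of smooth functions with the same bounds. We denote the limit of the form $\beta_i$ again by $\beta_i$.
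\end{remin}

Let $\cG\subset L^2(\Omega)\times L^2(\Omega,\R^n)$ consist of the pairs $(u,\xi)$ which are limits of uniformly integrable sequences $(u_j,du_j)$ with $u_j$ smooth. By a diagonal argument $\cG$ is a closed subspace. The chain rule for smooth Lipschitz functions holds in $\cG$, and so does the product rule for bounded $u$. In particular, the pairs with bounded $u$ are dense. We call $p\in L^2$ \emph{a divergence} of $Z\in L^2$ if
\[
 \int\bigl(\langle Z,\xi\rangle+pu\bigr)\,dm=0\qquad\text{for all }(u,\xi)\in\cG .
\]

Let $H$ be the space of first components of $\cG$, and let $\mathfrak A$ be the $\sigma$-algebra generated by $H$. Then $H$ is dense in $L^2(\mathfrak A)$, and divergences are unique up to functions orthogonal to $L^2(\mathfrak A)$. For $u\in H$ let $\nabla u$ be the $\xi$ of least norm with $(u,\xi)\in\cG$. The product rule shows that $\{\xi\mid(0,\xi)\in\cG\}$ is a module over $L^\infty(\mathfrak A)$. Hence the linear operator $\nabla$ also obeys the chain and product rules, and $\int|\nabla u|^2$ is a Dirichlet form on $L^2(\mathfrak A)$. We write $\Delta$ for its generator and $P_t$ for its Markov semigroup. We extend $P_t$ and the resolvents to $L^2(\Omega)$ by first taking the conditional expectation.

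\begin{dfn}
A \emph{gauge} is a field $\alpha=\beta+\xi$, where $(u,\xi)\in\cG$ and $\beta\in\{0,\beta_1,\dots,\beta_q\}$, together with a chosen divergence $\dv\alpha$. We put $\eps_\alpha=0$ for the choice $\beta=0$, and $\eps_\alpha=\eps$ otherwise. A \emph{weight} is a function $\theta\in H$ with positive upper and lower bounds, together with a chosen bounded divergence $\dv\nabla\theta$.
\end{dfn}

For $K\ge1$ fix a concave profile $k_K\le2K$ with $k_K(s)=s$ on $[0,K]$. Given a gauge and $p>0$, let $f_j$ be uniformly bounded smooth functions whose limit is the truncation of $pu-\dv\alpha$ at height $K$. Let $\hat g_j\ge g_j$ be metrics, possibly depending on $K$, with $\hat g_j\le(1+o(1))g_j$ for fixed $K$. Using Lemma \ref{solve} we solve, on $(M,\hat g_j,m_j)$,
\begin{equation}\label{approx}
 \dv X=p\tilde u-f_j,\qquad X=k_K(\tilde\alpha),\qquad\tilde\alpha=\beta+d\tilde u .
\end{equation}

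\begin{lem}\label{converge}
If $(u_j,du_j)$ represents $(u,\xi)$, then
\[
 \lim_{K\to\infty}\lim_j\int\bigl(|\tilde u-u_j|+|d\tilde u-du_j|\bigr)dm_j=0 .
\]
\end{lem}

\begin{proof}
The pair $(u,\xi)$ is the unique minimizer on $\cG$ of
\[
 I(v,\xi')=\int\bigl(\tfrac12|\beta+\xi'|^2+\tfrac p2v^2-(pu-\dv\alpha)v\bigr).
\]
The function $\tilde u$ minimizes $\int(G_K(|\beta+dv|)+\frac p2v^2-f_jv)\,dm_j$, where $G_K(s)=\int_0^sk_K$. The function $G_K$ is Lipschitz and at most $s^2/2$. Testing with truncations of $u_j$ therefore shows that the upper limit of these minima, as $j\to\infty$ and then $K\to\infty$, is at most $I(u,\xi)$.

If the lemma fails, it fails along a diagonal sequence with $K=K_j\to\infty$ as slowly as we like. We may assume that $f_j^2$ is uniformly integrable along it. Then $\int\tilde u^2$ and $\int G_{K_j}(|\tilde\alpha|)$ are bounded, so $(\tilde u,d\tilde u)$ is uniformly integrable. By Fatou's lemma its limit lies in $\cG$ and minimizes $I$. It is thus equal to $(u,\xi)$, a contradiction.
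\end{proof}

Let $\theta$ be a weight and $\alpha$ a gauge such that $\nabla\theta$ or $\dv\alpha$ is bounded. Put $\dv(\theta\alpha)=\theta\dv\alpha+\langle\nabla\theta,\alpha\rangle$ and
\[
 B(\theta,\alpha)=\int\Bigl(\tfrac12|\alpha|^2\dv\nabla\theta+\dv(\theta\alpha)\dv\alpha+\eps_\alpha^2\theta+\eps_\alpha|\alpha||\nabla\theta|\Bigr)dm .
\]
On a smooth weighted manifold this would be an upper bound for $\int\theta\,(\mathrm{Ric}+\nabla^2\phi)(\alpha,\alpha)$.

\begin{thm}[Bochner inequality]\label{bochner}
\begin{enumerate}[(a)]
\item We have $B(\theta,\alpha)\ge0$.
\item Assume that $c^j_k=2^k$ for all $j$, and that $\lim_jA_k(g_j,\mu_j)\le a$ for every close sequence. For $1\le i\le q$ let $\alpha_i=\beta_i+\xi_i$ be gauges, and let $\theta_i$ be weights with bounded gradients and $\sum\theta_i\le1$. Then
\[
 \sum_i\int\theta_i\bigl(\langle\alpha_i,\beta_i\rangle-\ell_k|\alpha_i|\bigr)\le2\Bigl(\frac a{2^k}\sum_iB(\theta_i,\alpha_i)\Bigr)^{1/2}+\Bigl(\frac a{\sigma_k}\sum_i\int\dv(\theta_i\alpha_i)^2\Bigr)^{1/2}.
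\]
\end{enumerate}
\end{thm}

\begin{proof}
We use a small parameter $\omega>0$ and take limits in the order $j\to\infty$, $K\to\infty$, $\omega\to0$. Constants $C$ are independent of $j,K,\omega$. Constants implied by $O(\cdot)$ may depend on $K$ and $\omega$. For each pair $(\theta,\alpha)$ in turn we perform three stretches, starting from the metric reached so far. The measure $m_j$ stays fixed.

\smallskip
\noindent\underline{Step 1:} The first two stretches gain second derivatives.

Solve \eqref{approx} for the gauge $\nabla\theta$ and call the solution $\tilde\theta$. We take $p$ so large that $p\theta-\dv\nabla\theta$ has a positive lower bound. Then $C^{-1}\le\tilde\theta\le C$ by the maximum principle. Stretch along $\delta^{1/2}\omega^{1/4}X$. In the new metric solve \eqref{approx} for $\alpha$ with $p=1$, and again stretch along $\delta^{1/2}\omega^{1/4}X$.

For a solution of \eqref{approx} we have $\langle X,\tilde\alpha\rangle\ge|X|^2$, and therefore
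\[
 (\dv X)^2+2X(\dv X)=p^2\tilde u^2-f_j^2+2p\langle X,\tilde\alpha-\beta\rangle-2\dv(f_jX)\ge-f_j^2-C-2\dv(f_jX).
\]
Also $sk_K'\le k_K\le s$. So by \eqref{graph} the second stretch changes $S$ by at least
\begin{equation}\label{gain}
 \delta\omega^{1/2}\bigl(C^{-1}|\nabla\tilde\alpha|^2\,1_{|\tilde\alpha|\le K}-C(1+f_j^2)-2\dv(f_jX)\bigr).
\end{equation}
The same holds for the first stretch, with $d\tilde\theta$ in place of $\tilde\alpha$. Put
\[
 D^2=|\nabla\tilde\alpha|^2\,1_{|\tilde\alpha|\le K}+|\nabla^2\tilde\theta|^2\,1_{|\nabla\tilde\theta|\le K},
\]
where each term is computed in the metric in which its equation was solved. From now on $f_j$ denotes the data for $\alpha$.

\smallskip
\noindent\underline{Step 2:} The third stretch produces $B$.

Choose a smooth compactly supported function $\chi_\omega\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/\omega]$ and satisfies $|s\chi_\omega'|\le\omega$. For a much smaller number $\omega'$, depending on $\omega$, set
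\[
 \chi_1=\chi_\omega(|\tilde\alpha|),\quad\chi_2=\chi_{\omega'}(|\nabla\tilde\theta|)\,\chi_{\omega'}(|\tilde u|),\quad\chi=\chi_1\chi_2,\quad Y=\chi\,\tilde\theta^{1/2}\tilde\alpha .
\]
We stretch along $\delta^{1/2}Y$. Let $U$ be the set where none of the three arguments lies beyond the support of its cut-off function. For large $K$ both equations \eqref{approx} are linear on $U$. There the connections of the successive metrics for this pair differ by $O(\delta)(1+D)$, and so do the divergences of $\tilde\alpha$ and $d\tilde\theta$ computed in them. These differences, and the last term of \eqref{small}, contribute $O(\delta^2)(1+D^2)$ to the change of $S$. For large $j$ this is absorbed by \eqref{gain}, and we omit such terms.

We have
\[
 Q(Y)=\chi^2\tilde\theta\,Q(\tilde\alpha)+\bigl\langle\nabla(\chi^2\tilde\theta),\nabla_{\tilde\alpha}\tilde\alpha-\tilde\alpha\dv\tilde\alpha\bigr\rangle,
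\]
where $\tr(\nabla\tilde\alpha\circ\nabla\tilde\alpha)\ge-\eps_\alpha^2$ and $\nabla_{\tilde\alpha}\tilde\alpha=\frac12\nabla|\tilde\alpha|^2+d\beta(\tilde\alpha,\cdot)$. Put $\Phi=-\int_{|\tilde\alpha|}^\infty s\chi_\omega(s)^2ds$. Then
\[
 \tfrac12\chi^2\langle\nabla\tilde\theta,\nabla|\tilde\alpha|^2\rangle=\dv(\chi_2^2\Phi\nabla\tilde\theta)-\chi_2^2\Phi\dv\nabla\tilde\theta-\Phi\langle\nabla\tilde\theta,\nabla\chi_2^2\rangle .
\]
On $U$ we have $|\tilde\alpha||\nabla\chi_1|\le\omega D$ and $|\nabla\chi_2|\le\omega'(D+|\tilde\alpha|+L)$, while $|\tilde\alpha|$ and $\Phi$ are bounded in terms of $\omega$. So if $\omega'$ is small enough, all terms containing a derivative of $\chi_1$ or $\chi_2$ are bounded by $C\omega(D^2+b)$, where
\[
 b=1+f_j^2+(\tilde u^2+|\nabla\tilde\theta|^2)1_U .
\]
For small $\omega$ the term $C\omega D^2$ is absorbed by \eqref{gain}.

Now sum over all pairs, and let $D^2$ denote the sum of the corresponding functions. The final metric $g'$ satisfies \eqref{step} with $G=C^{-1}\omega^{1/2}D^2$, with $|Z|=O(1+D)$, and with
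\[
 -\gamma=\sum\Bigl(\chi_2^2\Phi\dv\nabla\tilde\theta+\chi^2\bigl(\dv(\tilde\theta\tilde\alpha)\dv\tilde\alpha+\eps_\alpha^2\tilde\theta+\eps_\alpha|\tilde\alpha||\nabla\tilde\theta|\bigr)+C\omega^{1/2}b\Bigr).
\]
For fixed $K$ and $\omega$ this function is bounded uniformly in $j$. By Lemma \ref{converge} and \eqref{approx}, letting $j\to\infty$ and $K\to\infty$ removes the tildes from the first two terms of $\int\gamma\,dm$, and the integral of $b$ stays below $C$. Since $\int\dv\nabla\theta=0$, for small $\omega'$ we may then replace $\Phi$ by $\int_0^{|\alpha|}s\chi_\omega^2\,ds$ with an error of at most $\omega$. By dominated convergence the iterated limit of $-\int\gamma\,dm$ is $B:=\sum B(\theta,\alpha)$.

Lemma \ref{test} now provides close sequences $\mu=\zeta^2m$ with
\begin{equation}\label{master}
 C^{-1}\omega^{1/2}\int D^2d\mu+\frac{c_k}\delta\bigl(A_k(g,\mu)-A_k(g',\mu)\bigr)\le B+o(1)
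\end{equation}
in the iterated limit. For a single pair this proves (a).

\smallskip
\noindent\underline{Step 3:} We prove (b).

Choose a $k$-datum $(u_i',h)$ for $g$ which realizes $A_k(g,\mu)$ up to $\delta^2$, and put $r=\sqrt{\tr_gh}$. It is also a datum for $g'$, and $\tr_{g'}h\le r^2-\delta\sum|Y_i|_h^2$. Thus \eqref{master} and the assumption on $A_k$ give
\begin{equation}\label{surplus}
 \int\sum_i\frac{|Y_i|_h^2}r\,d\mu\le2^{1-k}B+o(1),\qquad\int\Bigl(r+\sigma_k\sum_iu_i'^2\Bigr)d\mu\le a+o(1).
\end{equation}
Let $\chi_0$ be a cut-off function which is $1$ on $[0,\frac32]$ and $0$ on $[2,\infty)$. Put $\hat\zeta=\min(\zeta,1)$ and
\[
 W_i=\hat\zeta^2\,\chi_0\Bigl(\sum_s\tilde\theta_s\Bigr)\prod_s\chi_{\omega'}(|\nabla\tilde\theta_s|)\cdot\chi\,\tilde\theta_i^{1/2}Y_i ,
\]
where $\chi$ belongs to the $i$-th pair. Insert $v=W_i$ into \eqref{datum}, integrate with respect to $m$, and sum:
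\begin{equation}\label{pair}
 \sum_i\int\bigl(\beta_i(W_i)-\ell_k|W_i|\bigr)dm\le\sum_i\int|W_i|_h\,dm+\sum_i\int u_i'\dv W_i\,dm .
\end{equation}
The left hand side tends to the left hand side of (b). By the Cauchy--Schwarz inequality and \eqref{surplus}, the first sum on the right is at most $(2a)^{1/2}(2^{1-k}B)^{1/2}+o(1)$. Finally,
\[
 |\dv W_i|\le\hat\zeta\Bigl(\chi^2|\dv(\tilde\theta_i\tilde\alpha_i)|+C\omega\hat\zeta(1+D)+O\bigl(|\nabla\zeta|+1_{\sum\tilde\theta_s\ge3/2}\bigr)\Bigr),
\]
where the constant in the last term is independent of $K$. The second term in the bracket tends to zero in $L^2(m)$ by \eqref{master}. So does the third, since $\mu$ is close and $\sum\theta_s\le1$. Together with \eqref{surplus}, this bounds the last sum in \eqref{pair} by the last term in (b), up to $o(1)$.
\end{proof}

\section{Heat flow and the key estimate}\label{s:heat}

We keep the setting of Section \ref{s:bochner}. The next lemma is where $q$ is replaced by $n$. Its proof uses the Bakry--Ledoux interpolation, see \cite{BGL}. Bamler \cite{Bam} proves a similar bound for heat kernels along the Ricci flow.

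\begin{lem}\label{fisher}
Let $\theta_1,\dots,\theta_q\in L^\infty(\Omega)$ have positive lower bounds and satisfy $\sum\theta_i\le1$. Put $N=\sum\int\theta_i$. Then $|\nabla P_t\theta_i|\le t^{-1/2}$ and
\[
 \sum_i\int\frac{|\nabla P_t\theta_i|^2}{P_t\theta_i}\le\frac{2n}t\,N\log\frac eN .
\]
\end{lem}

\begin{proof}
Let $\mathcal T$ be the space of bounded $u$ with bounded $\Delta u$. It is invariant under $P_t$, and it contains the resolvents of bounded functions. Every bounded $p\perp L^2(\mathfrak A)$ is a divergence of $\nabla1=0$. Theorem \ref{bochner}(a) thus gives $\int(\frac12p|\nabla u|^2+(\Delta u)^2)\ge0$ for all such $p$ and all $u\in\mathcal T$. Hence $|\nabla u|^2$ is $\mathfrak A$-measurable, and inequalities for it can be tested against positive functions in $\mathcal T$.

Let $f,\varphi\in\mathcal T$ have positive lower bounds, and put $u=P_{t-s}f$ and $\varphi_s=P_s\varphi$. Then
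\[
 \frac d{ds}\int\varphi_su^2=2\int\varphi_s|\nabla u|^2,\qquad\frac{d^2}{ds^2}\int\varphi_su^2=4B(\varphi_s,\nabla u)\ge0 .
\]
So $2t|\nabla P_tf|^2\le P_t(f^2)$, which extends to bounded $f$ by approximation. This proves the first claim. We may now assume that $f$ and $\varphi$ also have bounded gradients. Then $\varphi_su$ is a weight, and
\[
 \frac d{ds}\int\varphi_su\log u=\int\varphi_s\frac{|\nabla u|^2}u,\qquad\frac{d^2}{ds^2}\int\varphi_su\log u=2B(\varphi_su,\nabla\log u)\ge0 .
\]
It follows, again by approximation, that for $0<\inf f\le f\le1$
\begin{equation}\label{hamilton}
 t\,|\nabla\log P_tf|^2\le-\log P_tf .
\end{equation}

Fix a point of $\Omega$ where \eqref{hamilton} holds for the sums over all subfamilies of the $\theta_i$, and fix a unit vector $v\in\R^n$. Put $w_i=P_t\theta_i$, $w=\sum w_i$ and $z_i=\langle v,\nabla\log w_i\rangle$. Applying \eqref{hamilton} to the indices with $z_i>r$, and to those with $z_i<-r$, gives $\sum_{|z_i|>r}w_i\le2\min(w,e^{-tr^2})$. Integration in $r$ yields $\sum w_iz_i^2\le\frac2tw\log(e/w)$. Sum over a basis of $\R^n$ and apply Jensen's inequality.
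\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $\sigma_{k_0}=1$. We choose the other $\sigma_k$ successively, independently of the stationary sequence, so that the following implication holds:
\begin{itemize}
\item[$(*)$] If $c_k^j=2^k$ for all $j$ and $\lim A_k(g_j,\mu_j)\le a_k$ for all close sequences, then $\lim A_{k+1}(g_j,\mu_j)\le a_{k+1}/2$ for all close sequences.
\end{itemize}
This suffices. Indeed, if no $\eta$ works, there are counterexamples with $\eta_j\to0$ and fixed $k$, and their measures form a close sequence. Since $A_{k_0}\le a_{k_0}/2$ by \eqref{upper}, induction with $(*)$ gives a contradiction. The scheme is modeled on De Giorgi's iteration.

Suppose that $(*)$ fails for the close sequence $\mu_j=\zeta_j^2m_j$. Let $a'$ be the limit of the infima in \eqref{upper} at level $k+1$. Then $a'\ge a_*:=a_{k+1}/(2\sqrt n)$. Let $\sigma>0$ be small, as specified below, in terms of $n,q,L,k,\sigma_k$ only. Put $\sigma_{k+1}=\sigma a_*/(4L^2)$.

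\smallskip
\noindent\underline{Step 1:} We find weights for which all gauges are long.

The number $(\max_i|v_i|-\ell)_+$ is the maximum of $\sum(\langle v_i,J_i\rangle-\ell|J_i|)$ over $\sum|J_i|\le1$. By the minimax theorem the infimum in \eqref{upper} therefore equals
\[
 \sum_i\int\Bigl(\langle\beta_i,J_i\rangle-\ell_{k+1}|J_i|-\frac{p_i^2}{4\sigma_{k+1}}\Bigr)d\mu_j
\]
for some measurable vector fields with $\sum|J_i|\le1$ and with $\mu_j$-divergences $p_i\in L^2(\mu_j)$. With $\hat\zeta=\min(\zeta,1)$, the $m_j$-divergence of $\hat\zeta^2J_i$ differs from $\hat\zeta^2p_i$ by at most $2|\nabla\zeta|$. So it is bounded in $L^2(m_j)$. Passing to $\Omega$, we obtain fields $J_i$ with $\sum|J_i|\le1$ and
\begin{equation}\label{dual}
 a'\le\sum_i\int\bigl(\langle\beta_i+\xi_i,J_i\rangle-\ell_{k+1}|J_i|+\sigma_{k+1}u_i^2\bigr)\qquad\text{for all }(u_i,\xi_i)\in\cG .
\end{equation}

For small $\nu,\tau>0$ and $r=0,1,2,\dots$ put
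\[
 \theta_i^0=\frac{|J_i|+\nu}{1+q\nu},\qquad\theta_i^r=(1-\tau\Delta)^{-r}\theta_i^0,\qquad N=\sum_i\int\theta_i^0\le1,
\]
\[
 \cE_r=\min_{(u_i,\xi_i)\in\cG}\sum_i\int\bigl(\theta_i^r|\beta_i+\xi_i|^2+\sigma u_i^2\bigr),\qquad s_r=\sqrt{\cE_r/N}\le L .
\]
Insert the minimizer for $\cE_0$ into \eqref{dual} and use the Cauchy--Schwarz inequality. For small $\nu$, which we now fix, this gives $N(s_0-\ell_{k+1})\ge a'/2$. So $x=s_0-\ell_k$ satisfies
\begin{equation}\label{x}
 x\ge\ell_{k+1}-\ell_k,\qquad Nx\ge a_*/2 .
\end{equation}
In particular $x\ge a_*/2$ and $N\ge a_*/(2L)$.

\smallskip
\noindent\underline{Step 2:} We estimate the growth of $s_r$.

The operator $(1-\tau\Delta)^{-r}$ is the average of $P_t$ over a Gamma distribution, for which the mean of $1/t$ is $1/((r-1)\tau)$. By Lemma \ref{fisher} the gradients $\nabla\theta_i^r$ are bounded for $r\ge1$, and by convexity
\[
 I_r:=\sum_i\int\frac{|\nabla\theta_i^r|^2}{\theta_i^r}\le\frac{2nN\log(e/N)}{(r-1)\tau}\qquad(r\ge2).
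\]
The energy estimate for the resolvent gives $I_1\le C(q,\nu)/\tau$.

Fix $r\ge1$. Then $\theta_i=\theta_i^r$ is a weight with $\dv\nabla\theta_i=(\theta_i^r-\theta_i^{r-1})/\tau$. Let $(u_i,\xi_i)$ be the minimizer for $\cE_r$ and put $\alpha_i=\beta_i+\xi_i$. The Euler--Lagrange equation says that $\sigma u_i$ is a divergence of $\theta_i\alpha_i$. Hence $\alpha_i$ is a gauge with $\dv(\theta_i\alpha_i)=\sigma u_i$, and
\[
 \sum\int\theta_i\langle\alpha_i,\beta_i\rangle=\cE_r,\quad\sum\int(\sigma u_i)^2\le\sigma L^2,\quad\int\sigma u_i\dv\alpha_i=\sigma\int\langle\beta_i-\alpha_i,\alpha_i\rangle\le\sigma L^2 .
\]
Put $B=\sum B(\theta_i,\alpha_i)\ge0$. Using $(u_i,\xi_i)$ as a competitor for $\cE_{r-1}$ we obtain
\begin{equation}\label{growth}
 \frac{\cE_r-\cE_{r-1}}{2\tau}\ge\frac12\sum_i\int|\alpha_i|^2\dv\nabla\theta_i\ge B-q\sigma L^2-\eps^2N-\eps\sqrt{\cE_rI_r}.
\end{equation}
Write $y_r=s_r-\ell_k$. For small $\tau$, \eqref{growth} shows that $y_{r-1}\ge x/2$ implies $y_r\ge x/4$. Assume that this is the case. Theorem \ref{bochner}(b) reads
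\[
 Ns_ry_r\le2\sqrt{2^{-k}a_kB}+L\sqrt{a_k\sigma/\sigma_k}.
\]
By \eqref{x} the left hand side is at least $a_*^2/64$. We choose $\sigma$ so small that this implies
\[
 B-q\sigma L^2\ge bNs_r^2y_r^2,\qquad b:=\frac{2^kN}{8a_k}.
\]
Since $\cE_r-\cE_{r-1}\le2Ns_r(y_r-y_{r-1})$ and $s_r\ge y_r$, we arrive at
\begin{equation}\label{ode}
 \frac{y_r-y_{r-1}}\tau\ge by_r^3-\frac{4\eps^2}x-\eps\sqrt{I_r/N},\qquad y_0=x .
\end{equation}

\smallskip
\noindent\underline{Step 3:} We reach a contradiction.

The solution of $y'=by^3$ with $y(0)=x/2$ blows up before the time $t_*=3/(bx^2)$, whereas $y_r\le L$. So for small $\tau$ the two error terms in \eqref{ode}, multiplied by $\tau$ and summed over $r\tau\le t_*$, add up to at least $x/2$. Letting $\tau\to0$ we get
\[
 \frac x2\le\frac{4\eps^2t_*}x+2\eps\sqrt{2nt_*\log(e/N)} .
\]
From now on $C$ depends only on $n$. We conclude that $x^2\le C\eps^2t_*\log(e/N)$. Since $\log(e/N)\le2N^{-1/2}$ and $a_k\le2^{-k}$, this gives
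\[
 N^{3/2}x^4\le C\eps^24^{-k}.
\]
For $k<0$ we use $N\le1$. For $k\ge0$ we use $x\ge\ell_{k+1}-\ell_k\ge C^{-1}2^{-k/10}$. This yields
\[
 2^kNx\le\begin{cases}C\eps^{1/2}\,2^{k/2}&(k<0),\\ C\eps^{4/3}\,2^{-k/3}x^{-5/3}\le C\eps^{4/3}\,2^{-k/6}&(k\ge0).\end{cases}
\]
But \eqref{x} says that $2^kNx\ge C^{-1}2^{-|k|/6}$. This is a contradiction once $\eps$ is smaller than a constant depending only on $n$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\sigma_k$ and $\eta$ from Proposition \ref{key}, and let $0<T\le1$. We start with $g=g_0$ and $c=0$, so that $\cF\ge1$. For $k=k_0,\dots,k_1$ in turn we raise $c_k$ from $0$ to $2^k$, in increments $\iota\le\eta^2T/(\sqrt nL)$. By \eqref{upper} an increment lowers $\cF$ by at most $\iota\sqrt nL\le\eta^2T$. After each increment there are three cases.
\begin{enumerate}[(i)]
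\item If $\cF\ge\frac34$, we keep $g$.
\item If $\cF<\frac34$ and the new triple is $\eta$-stationary, we keep $g$. Proposition \ref{key}, applied to almost minimizers for the new $c$, shows that the increment has lowered $\cF$ by at most $\iota a_k$.
\item Otherwise we replace $g$ by a metric between $g$ and $(1+T)g$ which raises $\cF$ by more than $\eta^2T$.
\end{enumerate}
At the end $\cF\ge\frac34-\sum2^ka_k\ge\frac58$. Case (iii) raises $\min(\cF,1)$ by at least $\eta^2T$, so it occurs at most $\sqrt nL\,2^{k_1+1}/(\eta^2T)$ times. Hence the final metric satisfies $g_0\le g\le\Lambda g_0$, with $\Lambda$ independent of $T$.

For small $T$, Lemma \ref{gibbs} gives a measure $m$ and forms $\alpha_i=\beta_i+du_i$ with
\[
 S(g,m)\ge\tfrac9{16}+2\kappa(q)\sum_i(|\alpha_i|-1)_+-W,\qquad W=T\log\Bigl(1+\frac{dm}{dm_0}\Bigr).
\]
We remove $W$ by a conformal change. As $\int e^{W/T}dm_0=2$, we have $W\to0$ in $L^n$ for $T\to0$. Let $v$ be the first eigenfunction of $-\frac4{n-2}\Delta_g-W$, normalized by $\min v=1$. Since $g_0\le g\le\Lambda g_0$, its eigenvalue tends to $0$, and $v\to1$ uniformly by the De Giorgi--Nash--Moser estimates. A direct computation gives
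\[
 S\bigl(v^{\frac4{n-2}}g,\,v^{\frac4{n-2}}m\bigr)=v^{-\frac4{n-2}}\Bigl(S(g,m)-\frac4{n-2}\,\frac{\Delta_gv}v\Bigr).
\]
So for small $T$ the new pair satisfies the hypothesis of Proposition \ref{soft}, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume $\lambda(g)>0$, and by scaling $\lambda(g)=1$. Let $d>\dil_2(f)$. We show that $\deg f=0$ if $d$ is small in terms of $n$. Constants $C$ depend only on $n$. Put $D=\sqrt{10}D_n$ and $R=5D$.

\smallskip
\noindent\underline{Step 1:} There is a metric $g'\ge g$ with $\lambda(g')\ge\frac1{10}$ such that, for each closed curve $\gamma$ of $g'$-length at most $3R$, the curve $f\circ\gamma$ bounds a real $2$-chain of mass at most $Cd$.

The least mass of a real filling of a $1$-cycle in $\Sph^n$ is the supremum of its periods on the $1$-forms $b$ for which $db$ has comass at most $1$, see \cite{Fed}. It suffices to use coexact forms, and by elliptic estimates these form a precompact set in $C^0$. So there are finitely many smooth such forms $b_1,\dots,b_q$ which compute the supremum up to an error $d$, for all curves of length at most $3R\operatorname{Lip}(f)$.

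If $f$ is smooth, apply Theorem \ref{B} to $\beta_i=\frac{\eps_n}{2nd}f^*b_i$. For the resulting metric $g'$ and for $\gamma$ as above, we have $|\int_\gamma\beta_i|\le9R$, and the claim follows. If $f$ is only Lipschitz, we first smooth $f^*b_i$ by averaging over diffeomorphisms close to the identity. This preserves the bound on the exterior derivative up to a factor close to $1$. By Stokes' theorem it changes the periods on these curves by a uniformly small amount.

\smallskip
\noindent\underline{Step 2:} The fundamental class bounds in a Rips complex.

We use coefficients $\Bbbk=\mathbb Z$ if $M$ is orientable, and $\Bbbk=\mathbb Z/2$ otherwise. Let $\mathcal R_*$ be the chain complex generated by the ordered tuples of points of $M$ of $g'$-diameter at most $R$. A fine triangulation with ordered vertices defines a cycle $z\in\mathcal R_n$.

By Theorem \ref{width} there is a finite open cover of $M$ by sets of $g'$-diameter at most $2D$ whose nerve has dimension at most $n-2$. Choose a point in each set. For a sufficiently fine triangulation, send each vertex to a set which contains its closed star, and then to the chosen point. The prism operator shows that $z$ is homologous in $\mathcal R_*$ to its image. This image comes from an $n$-cycle of the nerve. Thus $z$ is a boundary in $\mathcal R_*$.

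\smallskip
\noindent\underline{Step 3:} The degree extends to a cocycle on $\mathcal R_*$.

Let $\mathcal C^j$ be the group of measurable functions $(\Sph^n)^{j+1}\to\Bbbk$ modulo null sets, with the Alexander--Spanier coboundary $\delta$. Let $\|\psi\|$ be the normalized measure of $\{\psi\ne0\}$. For a Lipschitz singular $k$-chain $c$ in $M$, $k\le n$, define $I(c)\in\mathcal C^{n-k}$ as follows. Its value at $(y_0,\dots,y_{n-k})$ is the intersection number of $f_*c$ with the geodesic simplex spanned by these points. With suitable signs we have $I\partial=\delta I$, and $I$ sends the fundamental cycle to the constant function $\pm\deg f$.

By Crofton's formula, $\|I(c)\|$ is at most $C$ times the $k$-volume of $f\circ c$. For a loop $\gamma$ as in Step 1, the integral intersection number with a simplex is, up to sign, that of any real filling with the boundary of the simplex. Since non-zero integers have modulus at least $1$, Crofton's formula gives
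\begin{equation}\label{link}
 \|I(\gamma)\|\le Cd .
\end{equation}
We also use the following observation of Gromov \cite{Gro}. If $\psi\in\mathcal C^j$ is a cocycle and $j\ge1$, then $\psi=\delta(\psi(y,\cdot))$ for almost all $y$. By Fubini's theorem, $\psi$ therefore has a primitive $\psi'$ with $\|\psi'\|\le\|\psi\|$.

We now define $\tilde I\colon\mathcal R_k\to\mathcal C^{n-k}$ for $k\le n$ such that $\tilde I\partial=\delta\tilde I$, and such that $\|\tilde I(\varsigma)\|\le Cd$ for all tuples $\varsigma$ of dimension $k\ge2$. On points we use $I$, and on pairs we apply $I$ to a minimizing $g'$-geodesic. If a tuple has sufficiently small diameter, we apply $I$ to the geodesic simplex which it spans. For the other tuples we choose, by induction on $k$, a primitive of $\tilde I(\partial\varsigma)$ as above. The bound follows from \eqref{link} for $k=2$, and from the induction hypothesis for $k\ge3$.

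Let $\varsigma$ have dimension $n+1$. Then $\tilde I(\partial\varsigma)\in\mathcal C^0$ is a cocycle, hence a constant function. For small $d$ we have $\|\tilde I(\partial\varsigma)\|\le Cd<1$, so it vanishes. Taking the triangulation in Step 2 sufficiently fine, we conclude that $\pm\deg f=\tilde I(z)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rough}]
For (a), approximate $g$ in $W^{1,p}$ by smooth metrics $g_\nu$. By the H\"older estimates in \cite[Section 3]{CHS}, the quadratic forms of $-4\Delta+\scal$ converge in norm on $W^{1,2}$. Hence $\liminf\lambda(g_\nu)\ge\sigma$. The area dilations converge as well, and Theorem \ref{A} applies.

For (b), use the doubling construction of \cite[Section 6]{CHS}. The doubled metric is Lipschitz, and it has $\scal\ge\sigma$ by \cite[Proposition 5.1]{LL}. On the second copy of $M$, compose $f$ with the map which folds $\Sph^n$ onto the given hemisphere. This produces a map of non-zero degree as in (a).
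\end{proof}

\end{document}
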